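\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Xx}{{\mathcal X}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\om}{{\omega}}
\newcommand{\Om}{{\Omega}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\ii}{{\sqrt{-1}}}
\newcommand{\ddb}{{\sqrt{-1}\partial\bar\partial}}
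\newcommand{\Sp}{{\rm Spin}(7)}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[dHYM connections on conjugate Calabi--Yau manifolds]
{Deformed Hermitian Yang--Mills connections on conjugate Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A deformed Hermitian Yang--Mills (dHYM) connection is the ``mirror'' of a special Lagrangian submanifold. Its existence on a Calabi--Yau manifold has been expected to be equivalent to an algebraic stability condition.

In this paper,
(1) we show that no algebraic condition has this property. For every $n\ge3$ and every subcritical angle, we construct a polarized Calabi--Yau $n$-fold with holonomy ${\rm SU}(n)$ and a line bundle, both defined over $\QQ(\sqrt2)$. With respect to the Ricci-flat metrics, the line bundle has a dHYM connection with that angle for one embedding of $\QQ(\sqrt2)$ into $\CC$, and has no dHYM connection for the other. The range of angles is optimal.

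(2) We deduce the same conclusion for deformed Donaldson--Thomas connections, on the product of $S^1$ and a Calabi--Yau threefold in the $G_2$-case, and on a Calabi--Yau fourfold in the ${\rm Spin}(7)$-case.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\om)$ be a compact connected K\"ahler manifold of dimension $n$ and $L\to X$ be a Hermitian line bundle. A Hermitian connection $\nabla$ is called a \emph{deformed Hermitian Yang--Mills (dHYM) connection} with phase $e^{\ii\theta}$ if
\[
F_\nabla^{0,2}=0,\qquad {\rm Im}\left(e^{-\ii\theta}(\om+F_\nabla)^n\right)=0.
\]
When $F_\nabla^{0,2}=0$, the \emph{angle function} of $\nabla$ is $\sum_j\arctan\lambda_j$, where the $\lambda_j$ are the eigenvalues of $-\ii F_\nabla$. The connection is dHYM for some phase if and only if this function is a constant, which we call the \emph{angle} of $\nabla$. An angle is supercritical, critical or subcritical according as its absolute value is larger than, equal to or smaller than $(n-2)\pi/2$.

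The equation was found in \cite{MMMS,LYZ} for Calabi--Yau manifolds with their Ricci-flat metrics. Much of the work on it is guided by an expected analogue of the Donaldson--Uhlenbeck--Yau theorem:
\[
\left\{\begin{tabular}{c}$L$ admits\\ a dHYM connection\end{tabular}\right\}
\ \overset{?}{\Longleftrightarrow}\
\left\{\begin{tabular}{c}$(X,[\om],L)$ satisfies an\\ algebraic stability condition\end{tabular}\right\}.
\]
Collins, Jacob and Yau \cite{CJY} proposed a condition on intersection numbers, and \cite[Conjecture 1.1]{CY} proposes Bridgeland stability. Kawai and Yamamoto \cite{KY} showed that, when the holonomy reduces, deformed Donaldson--Thomas (dDT) connections on $G_2$- and $\Sp$-manifolds come from dHYM connections with phase $1$. They therefore suggested that the existence of these dDT connections should be a stability condition as well.

For supercritical angles on projective manifolds, the expectation is a theorem, by the work of Chen \cite{Chen} and Chu, Lee and Takahashi \cite{CLT}. The critical angle was recently settled in \cite{FYZ,FLZZ}. The subcritical range is nonempty when $n\ge3$, and it contains the large volume limit, where the angle tends to $0$. In this paper, we show that the expectation is false at every subcritical angle, in the original Ricci-flat setting, whatever algebraic stability condition is chosen.

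\subsection{dHYM connections on conjugate Calabi--Yau manifolds}

Our main result is the following.

\begin{theorem}[Theorem \ref{thm:main}]\label{mainthm:family}
Let $n\ge3$ and $|\theta|<(n-2)\pi/2$. There exist a smooth projective family $\{X_s\}_{s\in\Sigma}$ of $n$-folds with trivial canonical bundle over a Zariski open subset $\Sigma$ of the affine line, a relatively ample line bundle $H$ and a line bundle $L$ on the family, all defined over $\QQ$, and real numbers $R,\delta>0$ with the following properties. Give $X_s$ the Ricci-flat K\"ahler metric in the class $R\,c_1(H_s)$.
\begin{enumerate}
\item Each $X_s$ is simply connected and has holonomy ${\rm SU}(n)$.
\item If $|s-1|<\delta$, then $L_s$ admits a dHYM connection with angle $\theta$.
\item If $0<|s|<\delta$, then $L_s$ admits no dHYM connection with any phase. Moreover, the angle function of every Hermitian connection of $L_s$ with $F_\nabla^{0,2}=0$ has oscillation at least $\delta$.
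\end{enumerate}
\end{theorem}

For $n=3$, the $X_s$ are Schoen's fiber products of rational elliptic surfaces \cite{Sch}. For $\theta=0$, the class $c_1(L)$ can be made arbitrarily small compared with the K\"ahler class.

To explain the consequence for stability, let $\tau$ be a field automorphism of $\CC$. Applying $\tau$ to the defining equations of $(X,H,L)$ gives the \emph{conjugate} $(X^\tau,H^\tau,L^\tau)$. The two are isomorphic as abstract schemes with line bundles. Hence they have the same subvarieties, intersection numbers, test configurations and derived categories. Any condition formulated in these terms, for a fixed $R$, holds for one if and only if it holds for the other.

\begin{theorem}[Corollary \ref{cor:conj}]\label{mainthm:conj}
Let $n\ge3$ and $|\theta|<n\pi/2$. On polarized Calabi--Yau $n$-folds with their Ricci-flat metrics, the existence of a dHYM connection with angle $\theta$ is invariant under conjugation if and only if $|\theta|\ge(n-2)\pi/2$. For $|\theta|<(n-2)\pi/2$, there is a counterexample with holonomy ${\rm SU}(n)$ defined over $\QQ(\sqrt2)$.
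\end{theorem}

The ``if'' part follows at once from \cite{CLT,FLZZ}, and the converse is the new statement. Theorem \ref{mainthm:family} also shows that the locus where a solution exists is not Zariski open. Thus it is not the stable locus of any Bridgeland stability condition on the family in the sense of \cite{BLMNPS}, such as those constructed in \cite{LLL}.

Particular stability conditions were already known to fail. Collins and Shi \cite{CS} found Bridgeland stable line bundles without dHYM connections on the blow-up of $\PP^2$, and Zhang \cite{Zh} showed that the inequalities of \cite{CJY} are not sufficient on all K\"ahler manifolds. In both cases, another algebraic or numerical criterion does decide existence (see \cite{CLT,Fan}). Numerical criteria on special manifolds with large symmetry groups are studied in \cite{JS,COS}. For the subcritical special Lagrangian equation on domains in $\RR^n$, singular solutions were constructed in \cite{NV,WY,MS}. The work closest in spirit to ours is that of Mooney and Savin \cite{MS}, where the comparison principle selects a solution whose gradient graph is not minimal. It suggested to us that the comparison principle can conflict with the cohomological value of the angle. That conjugation need not preserve transcendental properties of a variety goes back to Serre \cite{Se}.

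We describe the proof. As $s\to0$, the manifold $X_s$ degenerates to an orbifold with $A_1$-singularities along a submanifold $\Dd$ of codimension $2$. We choose $L$ with nonzero degree on the vanishing spheres, and such that its cohomological angle on $\Dd$ is smaller than $\theta$ by an amount of order $\eta\ll1$. A sharp Schwarz lemma for the Ricci-flat metrics then forces the potential of any solution to have a logarithmic pole along $\Dd$. We also arrange that the \emph{pointwise} angle along $\Dd$ of a reference solution on the orbifold is not constant. Near a point where it is below $\theta$, the pole pulls the potential down by an amount of order $1/|\log\eta|$. This cannot be reconciled with the angle $\theta$ when the class is within a power of $\eta$ of the reference class. Near $s=1$, on the other hand, solutions exist for a fixed open set of classes.

\subsection{$G_2$- and $\Sp$-dDT connections}

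Combining the case $\theta=0$ with the reduction theorems of \cite{KY}, we answer the question on stability raised there in the negative, as far as algebraic conditions are concerned.

\begin{theorem}[Theorem \ref{thm:dDT}]\label{mainthm:dDT}
For $n=3,4$, there are conjugate polarized Calabi--Yau $n$-folds with line bundles $(X,L)$ and $(X^\tau,L^\tau)$ with the following properties.
\begin{enumerate}
\item If $n=3$, the moduli space of $G_2$-dDT connections of the pullback of the line bundle is a circle on $S^1\times X$ and is empty on $S^1\times X^\tau$.
\item If $n=4$, the moduli space of $\Sp$-dDT connections of the line bundle is a point on $X$ and is empty on $X^\tau$.
\end{enumerate}
\end{theorem}

All these results concern smooth connections. They leave open a correspondence between stability and some notion of generalized solution. They also do not exclude a stability condition that depends transcendentally on $X$.

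\subsection*{Organization of this paper}
Section \ref{sec:basic} collects facts on the angle function. Section \ref{sec:family} constructs the family, and Section \ref{sec:metric} studies its Ricci-flat metrics. Section \ref{sec:obs} contains the obstruction (Theorem \ref{thm:obs}), on which all the main results rest. Theorems \ref{mainthm:family} and \ref{mainthm:conj} are proved in Section \ref{sec:main}, and Theorem \ref{mainthm:dDT} in Section \ref{sec:dDT}. Appendix \ref{app:glue} gives a gluing construction, which is needed only when $\theta\ne0$. Appendix \ref{app:notation} lists the notation.

\section{Basics on the angle function}\label{sec:basic}

All $(1,1)$-forms in this paper are real. We write $\Delta_\om u=\tr_\om\ddb u$.

\subsection{Linear algebra}
Let $(V,\om)$ be a Hermitian vector space of dimension $n$. For a $(1,1)$-form $\alpha$, denote by $\lambda_1(\alpha)\ge\dots\ge\lambda_n(\alpha)$ its eigenvalues, and set $|\alpha|=\max_j|\lambda_j(\alpha)|$ and
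\[
\Theta_\om(\alpha)=\sum_j\arctan\lambda_j(\alpha),\qquad
r_\om(\alpha)=\prod_j\sqrt{1+\lambda_j(\alpha)^2}.
\]
These are smooth functions of $(\om,\alpha)$, and
\begin{equation}\label{eq:polar}
(\om+\ii\alpha)^n=r_\om(\alpha)e^{\ii\Theta_\om(\alpha)}\om^n.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $\beta\ge0$ be a $(1,1)$-form of rank at most $1$.
\begin{enumerate}
\item We have $|\Theta_\om(\alpha')-\Theta_\om(\alpha)|\le n|\alpha'-\alpha|$. If $\alpha\le\alpha'$, then $\Theta_\om(\alpha)\le\Theta_\om(\alpha')$.
\item We have $\Theta_\om(\alpha+\beta)\le\pi/2+\sum_{j=1}^{n-1}\arctan\lambda_j(\alpha)$.
\item Let $(V',\om')$ have dimension $n-2$, and let $p:V\to V'$ be a complex linear map with $p^*\om'\le(1+\eps)\om$, where $\eps\ge0$. For a $(1,1)$-form $\gamma$ on $V'$ and $m>|\gamma|$, we have
\[
\Theta_\om\bigl(\beta+p^*\gamma-m(\om-p^*\om')\bigr)\le\Theta_{\om'}(\gamma)+\frac1m+2nm\eps.
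\]
\end{enumerate}
\end{lemma}

\begin{proof}
The min--max principle gives (1). It also gives $\lambda_{j+1}(\alpha+\beta)\le\lambda_j(\alpha)$, and hence (2).

For (3), the form $p^*(\gamma+m\om')$ is semipositive of rank at most $n-2$. For $j\le n-2$, its $j$-th eigenvalue is at most $(1+\eps)(\lambda_j(\gamma)+m)$. To see this, restrict it to the preimage of the span of the eigenvectors of $\gamma$ with indices $\ge j$, which has codimension at most $j-1$. Thus $\alpha=p^*(\gamma+m\om')-m\om$ satisfies $\lambda_j(\alpha)\le\lambda_j(\gamma)+2m\eps$ for $j\le n-2$, and $\lambda_{n-1}(\alpha)=-m$. Now use (2) and $\pi/2-\arctan m\le1/m$.
\end{proof}

\subsection{Compact K\"ahler manifolds}
Let $(X,\om)$ be a compact connected K\"ahler $n$-fold. A smooth closed $(1,1)$-form $\alpha$ with $\Theta_\om(\alpha)\equiv\theta$ will be called a \emph{solution with angle $\theta$}. A line bundle $L$ has a dHYM connection with angle $\theta$ if and only if the class $-2\pi c_1(L)$ contains such a solution.

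The linearization $\Ll$ of $u\mapsto\Theta_\om(\alpha+\ddb u)$ is elliptic: in a unitary frame diagonalizing $\alpha$, it is $\Ll u=\sum_ju_{j\bar j}/(1+\lambda_j^2)$. At a solution, differentiating \eqref{eq:polar} gives
\begin{equation}\label{eq:lin}
(\Ll u)\,r_\om(\alpha)\,\om^n=n\,\ddb u\wedge{\rm Re}\left(e^{-\ii\theta}(\om+\ii\alpha)^{n-1}\right).
\end{equation}
So the kernel of $\Ll$ consists of the constants, and its image consists of the functions of mean zero for $r_\om(\alpha)\om^n$. For a class $a$, set $Z(a)=\int_X([\om]+\ii a)^n$. The following facts are standard (compare \cite{JY}).

\begin{lemma}\label{lem:standard}
\,
\begin{enumerate}
\item If $\alpha,\alpha'$ are cohomologous and $\Theta_\om(\alpha')\ge\Theta_\om(\alpha)$ everywhere, then $\alpha'=\alpha$.
\item A solution persists under small smooth deformations of the complex structure, the K\"ahler form and the $(1,1)$-class. The deformed solution and its angle depend smoothly on the parameters.
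\item If $\Theta_\om(\alpha)$ has oscillation less than $\pi$, then $Z([\alpha])\ne0$, and some value of $\arg Z([\alpha])$ lies between $\min\Theta_\om(\alpha)$ and $\max\Theta_\om(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), write $\alpha'=\alpha+\ddb u$. Then $u$ is a subsolution of a linear elliptic operator without zeroth order term, so it is constant. For (2), apply the implicit function theorem to $(u,c)\mapsto\Theta_\om(\alpha+\ddb u)-c$, with $u$ taken modulo constants. For (3), integrate \eqref{eq:polar}.
\end{proof}

\section{The family of Calabi--Yau manifolds}\label{sec:family}

We fix $n\ge3$ and construct $X_s$ as the fiber product of two anticanonical fibrations over $\PP^1$.

\subsection{Two fibrations}
Let $f$ be the Fermat polynomial of degree $2n-2$ on $\PP^{n-2}$, and let $D=\{z^2=f\}$ be the associated double cover. In the bundle of lines in $\Oo\oplus\Oo(n-1)^{\oplus2}$ over $\PP^{n-2}$, with fiber coordinates $[z_0:z_1:z_2]$, set
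\[
\bar B=\{z_1z_2=fz_0^2\}.
\]
This is a smooth rational variety of dimension $n-1$. By adjunction, $z_1$ and $z_2$ are anticanonical sections. They vanish transversally along $\Gamma=\{z_1=z_2=f=0\}$. Let $B$ be the blow-up of $\bar B$ along $\Gamma$, and set
\[
\sigma=\frac{z_1-z_2}{z_1+z_2}:B\to\PP^1.
\]
Let $N_B\subset H^{1,1}(B,\RR)$ be spanned by the three line bundles associated with the hyperplane class of $\PP^{n-2}$, the divisor of $z_0$ and the exceptional divisor. These are defined over $\QQ$. The space $N_B$ contains K\"ahler classes, the pullback of an ample class of $\bar B$, and the class of a fiber of $\sigma$.

Next, on $\PP^1\times\PP^1$ with coordinates $t=t_1/t_0$ and $x=x_1/x_0$, set
\[
P=x_1^4-x_0^4,\qquad g=(t_0+t_1)x_0^2.
\]
Let $S_s$ be the double cover given in the total space of $\Oo(1,2)$ by
\begin{equation}\label{eq:Ss}
y^2=t_0t_1P+s^2g^2=t_0t_1x_1^4+\left(s^2(t_0+t_1)^2-t_0t_1\right)x_0^4.
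\end{equation}
We regard it as a fibration over the $t$-line. Let $T$ be the elliptic curve $\{y'^2=P\}$. Denote by $\kappa_2$ the pullback of the class of a point of the $x$-line, and by $\ff$ the class of a fiber of either fibration.

\begin{lemma}\label{lem:fib}
Suppose that $s(4s^2-1)\ne0$.
\begin{enumerate}
\item Both $B$ and $S_s$ are smooth and rational. Both fibrations have anticanonical fibers and admit a section.
\item The critical values are $\sigma=\pm1$ for $B$. For $S_s$ they are $t=0,\infty$ and the roots of $s^2(1+t)^2=t$.
\item Over a disc of regular values, the fibrations are holomorphic products, with fibers $D$ and $T$ respectively. Let $\xi$ be a smooth closed $(1,1)$-form on $B$ with class in $N_B$, or on $S_s$ with class in $\RR\kappa_2+\RR\ff$. Over the disc, $\xi$ is the sum of the pullback of its restriction to any given fiber and $\ddb$ of a smooth function.
\end{enumerate}
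\end{lemma}

\begin{proof}
The coefficients of $x_1^4$ and $x_0^4$ in \eqref{eq:Ss} have four distinct simple zeros in total. So the branch curve is smooth, and these zeros are the critical values. We have $K_{S_s}=\Oo(-1,0)$. The surface is a conic bundle over the $x$-line, and $\{x=1,\ y=sg\}$ is a section. For $B$, the exceptional curves over points of $\Gamma$ are sections.

The fiber $\{z_1=cz_2\}$ of $B$, for $c\ne0,\infty$, is identified with $D$ by $z=\sqrt c\,z_2/z_0$. In this trivialization, the three line bundles spanning $N_B$ are pullbacks from $D$, since $z_0\ne0$ and the exceptional divisor is $\{z=0\}$. The fibration $S_s$ is trivialized by rescaling $x_0$ and $x_1$, and then $\Oo(0,1)$ is a pullback from $T$. This proves (3) for curvature forms of these line bundles. The general case follows by linearity and the $\partial\bar\partial$-lemma.
\end{proof}

\subsection{The fiber product}
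Fix a rational number $0<q<1$, and map $B$ to the $t$-line by $t=-1+q\sigma$. Set
\[
X_s=B\times_{\PP^1}S_s,\qquad M=B\times\PP^1,\qquad N_M=N_B\oplus\RR\kappa_2\subset H^{1,1}(M,\RR),
\]
where the second factor of $M$ is the $x$-line. Thus $X_s$ is the double cover of $M$ defined by \eqref{eq:Ss} in the total space of $-K_M$. We use the same symbol for a class, form or function on $M$ and for its pullbacks. Let $\Sigma$ be the set of $s$ such that $s(4s^2-1)\ne0$ and the two fibrations have no common critical value. It is a Zariski open set defined over $\QQ$, and $1\in\Sigma$.

\begin{lemma}\label{lem:CY}
For $s\in\Sigma$, the variety $X_s$ is smooth and simply connected with trivial canonical bundle, and its Ricci-flat K\"ahler metrics have holonomy ${\rm SU}(n)$.
\end{lemma}

\begin{proof}
Since the critical values are disjoint, $X_s$ is a smooth anticanonical divisor of the rational variety $B\times S_s$. So $K_{X_s}$ is trivial. The sequence $0\to K_{B\times S_s}\to\Oo\to\Oo_{X_s}\to0$ shows that $X_s$ is connected and $h^{0,j}(X_s)=0$ for $0<j<n$.

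The complement of a smooth fiber in $B$ or $S_s$ is simply connected. Indeed, its fundamental group is normally generated by a meridian of the fiber, and a meridian bounds a disc in a section. Divide $\PP^1$ into two discs $\Delta_1,\Delta_2$ containing the critical values of $B$ and $S_s$, respectively. The two halves of $X_s$ are diffeomorphic to $B|_{\Delta_1}\times T$ and $D\times S_s|_{\Delta_2}$, with fundamental groups $\pi_1(T)$ and $\pi_1(D)$. Each of these groups comes from a common fiber $D\times T$ and maps trivially to the other half. So $\pi_1(X_s)=1$ by van Kampen's theorem. The holonomy is then ${\rm SU}(n)$ by the decomposition theorem \cite{Be}.
\end{proof}

\subsection{The central fiber}\label{sec:central}
Let $Y=\{y''^2=t_0t_1\}$ be the double cover of $B$ branched along the smooth fibers $D_0,D_\infty$ over $t=0,\infty$. It is smooth with trivial canonical bundle. Setting $y=y'y''$, we have
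\[
X_0=(Y\times T)/\iota,
\]
where $\iota$ is the product of the two covering involutions. The fixed locus $\Dd=\{t_0t_1=P=0\}$ consists of eight copies of $D$. We identify $\Dd$ with the singular set of $X_0$ and with its image in $M$. Let $\Xx$ be the total space of the family over $\Sigma\cup\{0\}$. Then $s$ is a submersion on $\Xx\setminus\Dd$.

Near $\Dd$, set $w_1=t_0t_1/(t_0+t_1)^2$, $w_2=P/x_0^4$ and $w_3=y/g$. Then \eqref{eq:Ss} becomes
\[
Q_s:\quad w_3^2=w_1w_2+s^2.
\]
Choose Hermitian metrics on $\Oo(1,0)$ and $\Oo(0,1)$ such that $|t_0+t_1|=1$ near $t=0,\infty$ and $|x_0|=1$ near the zeros of $P$. Set
\[
\rho=|t_0t_1|+|P|,\qquad U_s(\eps)=X_s\cap\{\rho\le\eps\}.
\]
The function $\rho$ is continuous on $M$, smooth on $Y\times T$, and equal to $|w_1|+|w_2|$ near $\Dd$. On $Y\times T$ we have normal coordinates $\zeta=(\zeta_1,\zeta_2)$ along $\Dd$ with $w_j=\zeta_j^2$, so that $\rho=|\zeta|^2$.

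By Lemma \ref{lem:fib} (3), a neighborhood of $\Dd$ in $M$ is the product of $\Dd$ and a bidisc with coordinates $(w_1,w_2)$. Denote by $p$ the projection to $\Dd$. For small $\eps$, the set $U_s(\eps)$ is the product of $\Dd$ and a compact subset of $Q_s$.

\subsection{A class which does not come from $M$}
On $\{P\ne0\}\subset\Xx$, define
\[
\beta=\ddb\log\frac{|y-sg|^2+|P|^2}{|P|},\qquad\beta_s=\beta|_{X_s}.
\]
Let $W=\{y-sg=P=0\}$, and let $I$ be the involution $y\mapsto-y$.

\begin{lemma}\label{lem:beta}
The form $\beta$ extends smoothly to $\Xx\setminus\Dd$, and the following hold.
\begin{enumerate}
\item For $s\in\Sigma$, the class $e=[\beta_s]$ equals $2\pi(2\kappa_2-[W])$, and $I^*e=-e$.
\item For small $\eps$, the form $\beta_s$ is semipositive of rank at most $1$ on $U_s(\eps)\setminus\Dd$.
\item We have $\beta_0=\ddb\log\rho$ on $X_0\setminus\Dd$.
\item There is a constant $c\ge0$ such that, for $\kappa,a\in N_M$, $\nu\in\RR$ and $s\in\Sigma$,
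\[
\int_{X_s}\left(\kappa+\ii(a+\nu e)\right)^n=\frac12\int_{Y\times T}(\kappa+\ii a)^n+c\nu^2\int_\Dd(\kappa+\ii a)^{n-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(y-sg)(y+sg)=t_0t_1P$. Consider a point of $W\setminus\Dd$. If $t_0t_1\ne0$ there, the ideal of $W$ is generated by $y-sg$. Otherwise $y+sg=2sg\ne0$, and it is generated by $P$. So $W$ is a Cartier divisor on $\Xx\setminus\Dd$ and $\beta$ extends smoothly. The Poincar\'e--Lelong formula gives $e=\pi[\{P=0\}]-2\pi[W]$. Since $\{P=0\}=W+I(W)$, we obtain (1).

On $U_s(\eps)$, the form $\beta_s$ is the pullback of the Fubini--Study form by the map $[w_3-s:w_2]=[w_1:w_3+s]$ to $\PP^1$. This gives (2). Statement (3) follows from $|y|^2=|t_0t_1||P|$ on $X_0$.

In (4), the odd powers of $e$ do not contribute, by (1). The class $e$ is pulled back from the surface $S_s$, where it is orthogonal to the ample class $\kappa_2+\ff$. Hence $e^3=0$, and by the Hodge index theorem $e^2$ is a nonpositive multiple of the class of a fiber $D$ of $X_s\to S_s$. Finally, $X_s$ and $Y\times T$ cover $M$ with degrees $2$ and $4$.
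\end{proof}

\section{The Ricci-flat metrics}\label{sec:metric}

Let $\kappa_1\in N_B$ be a rational K\"ahler class. Set $\kappa=\kappa_1+\kappa_2$, and fix a K\"ahler form $\hat\om\in\kappa$ on $M$. For $s\in\Sigma$, let
\[
\om_s=\hat\om+\ddb\varphi_s
\]
be the Ricci-flat metric on $X_s$. Let $\om_Y\in\kappa_1$ and $\om_T\in\kappa_2$ be the Ricci-flat metrics on $Y$ and $T$, and write
\[
\om_0=\om_Y+\om_T=\hat\om+\ddb\varphi_0,\qquad\om_\Dd=\om_0|_\Dd
\]
on $Y\times T$. Convergence on $X_0\setminus\Dd$ as $s\to0$ is understood in local holomorphic product coordinates on $\Xx\setminus\Dd$.

\subsection{Convergence}

\begin{proposition}\label{prop:conv}
After adding constants, the $\varphi_s$ are uniformly bounded for small $s\ne0$, and $\varphi_s\to\varphi_0$ smoothly on compact subsets of $X_0\setminus\Dd$.
\end{proposition}

\begin{proof}
Rong and Zhang \cite[Theorem 1.4 and Section 3]{RZ} prove the following. Consider a polarized smoothing, with trivial relative canonical bundle, of a simply connected projective variety with canonical Gorenstein singularities and trivial canonical sheaf. Then the Ricci-flat metrics converge smoothly, on compact subsets of the regular part, to the singular Ricci-flat metric of \cite{EGZ}. Their normalized potentials with respect to a Fubini--Study metric are uniformly bounded. (For the latter, see also \cite{DGG}.)

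Our family satisfies these hypotheses. The singularities of $X_0$ are transversally $A_1$, and the relative canonical bundle is trivial by adjunction. Since $X_0$ is normal, $\pi_1(X_s)\to\pi_1(X_0)$ is onto, so $X_0$ is simply connected. By the uniqueness in \cite{EGZ}, the limit metric is $\om_0$.

Replacing the Fubini--Study form by $\hat\om$ changes the potentials by a fixed smooth function on $\Xx$. So the $\varphi_s$ are uniformly bounded. By elliptic estimates, they converge smoothly on compact subsets of $X_0\setminus\Dd$ along subsequences. Each limit differs from $\varphi_0$ by a bounded pluriharmonic function on $(Y\times T)\setminus\Dd$, which extends across $\Dd$ and is constant.
\end{proof}

\subsection{A sharp Schwarz lemma}
Proposition \ref{prop:conv} does not describe $\om_s$ near the vanishing cycles. The following estimate is all that we need there. It is essential that the constant tends to $1$.

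\begin{proposition}\label{prop:Schwarz}
There is $C>0$ such that, for each small $\eps>0$ and all $s\ne0$ sufficiently small depending on $\eps$,
\[
p^*\om_\Dd\le(1+C\sqrt\eps)\,\om_s\qquad\text{on }U_s(\eps).
\]
\end{proposition}

\begin{proof}
Write $\Delta=\Delta_{\om_s}$, and let $\Lambda_s$ be the largest eigenvalue of $p^*\om_\Dd$ with respect to $\om_s$. All constants below are independent of $s$ and $\eps$.

First, we show that $\Lambda_s$ is bounded. Set $\mu=\tr_{\om_s}\hat\om$. The Chern--Lu inequality \cite{Lu} for $X_s\to M$ gives $\Delta\log\mu\ge-K\mu$, and we have $\Delta\varphi_s=n-\mu$. The maximum principle for $\log\mu-(K+1)\varphi_s$ and Proposition \ref{prop:conv} give $\mu\le C$. Since $p$ factors through $M$, we obtain $\Lambda_s\le C$.

Next, we show that
\begin{equation}\label{eq:w}
\Delta|w|\ge c>0\qquad\text{on }U_s(\eps),
\end{equation}
where $w=(w_1,w_2,w_3)$, which does not vanish on $Q_s$. On $\CC^3\setminus\{0\}$, we have $\ddb|w|\ge(4|w|)^{-1}\ddb|w|^2$. On $Q_s$, with $\Om_Q=dw_1\wedge dw_2/(2w_3)$, we have
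\[
\left(\ddb|w|^2\right)^2=2\left(|w_1|^2+|w_2|^2+4|w_3|^2\right)\Om_Q\wedge\overline{\Om_Q}.
\]
Hence $(\ddb|w|)^2\ge\Om_Q\wedge\overline{\Om_Q}/8$. The holomorphic volume form $\Om_s$ of $X_s$ is $1/y$, regarded as a section of the pullback of $K_M$. The constant ratio of $\om_s^n$ to $\Om_s\wedge\overline{\Om_s}$ converges by Proposition \ref{prop:conv}. Using $\Lambda_s\le C$, we obtain
\[
\om_s^n\le C\,\Om_Q\wedge\overline{\Om_Q}\wedge p^*\om_\Dd^{n-2}
\le C'\left(\ddb|w|\right)^2\wedge\om_s^{n-2}\le C'(\Delta|w|)^2\om_s^n.
\]
Since $\Delta|w|\ge0$, this proves \eqref{eq:w}.

Now suppose that $\log\Lambda_s+A|w|$ attains its maximum over $U_s(\eps)$ at an interior point $o$. Choose a $(1,0)$-covector $\xi$ at $p(o)$ with $|p^*\xi|^2_{\om_s}=\Lambda_s(o)|\xi|^2_{\om_\Dd}\ne0$. Extend it with constant coefficients in one of finitely many fixed holomorphic charts of $\Dd$. Then $\ddb\log|\xi|^2\le K'\om_\Dd$ with a uniform $K'$. The function
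\[
\log|p^*\xi|^2_{\om_s}-p^*\log|\xi|^2_{\om_\Dd}+A|w|
\]
has a local maximum at $o$. Its first term is subharmonic by the Bochner formula, because $p^*\xi$ is holomorphic and $\om_s$ is Ricci-flat. So $0\ge-nK'\Lambda_s(o)+Ac$. This is impossible for a fixed large $A$. Hence the maximum is attained on $\{\rho=\eps\}$.

On $\{\rho=\eps\}$, the function $\Lambda_s$ converges to the corresponding function $\Lambda_0$ for $\om_0$. On $Y\times T$, the map $p$ is invariant under the isometry $\iota$. So along $\Dd$ its differential is the orthogonal projection, and $\Lambda_0=1$ there. Since $\Lambda_0$ is Lipschitz, $\Lambda_0\le1+C\sqrt\rho$. As $|w|\le2\eps+|s|$ on $U_s(\eps)$, the proof is completed.
\end{proof}

\subsection{Dependence on the K\"ahler class}
Here we let $\kappa_1$ vary in the open convex cone $\mathcal C\subset N_B$ of K\"ahler classes. For $b\in N_B$, let $\chi_b$ be the $\om_Y$-harmonic representative of $b$ on $Y$. It is the unique closed $(1,1)$-form in this class with constant trace. We regard $D_0$ as a divisor of $Y$.

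\begin{proposition}\label{prop:nonconst}
For $\kappa_1$ in a dense open subset of $\mathcal C$, there is $b\in N_B$ such that the trace of $\chi_b|_{D_0}$ with respect to $\om_Y|_{D_0}$ is not constant.
\end{proposition}

\begin{proof}
Let $\mathcal V(\kappa_1)$ be the volume form of $\om_Y|_{D_0}$, normalized to have mass $1$. The analytic implicit function theorem, applied to the Monge--Amp\`ere equation in H\"older spaces, shows that $\om_Y$ depends real analytically on $\kappa_1$. Its derivative in the direction $b$ has constant trace, so it is $\chi_b$. Thus $d\mathcal V(b)=0$ if and only if the trace in the statement is constant. By analyticity, it suffices to show that $\mathcal V$ is not constant on $\mathcal C$.

On $\bar B$, the sections $t_0,t_1$ are independent linear combinations of $z_1,z_2$, so they give normal coordinates along $\Gamma$. The double cover $\bar Y$ of $\bar B$ branched along $\{t_0t_1=0\}$ is an orbifold with $A_1$-singularities along $\Gamma$, and $Y\to\bar Y$ is its crepant resolution. Let $\kappa_1$ tend along a segment in $\mathcal C$ to the pullback of an ample class of $\bar B$. By \cite[Theorem 1.1]{To} and \cite[Corollary 1.1]{RuZ}, the metrics $\om_Y$ converge smoothly away from the exceptional divisor to the Ricci-flat orbifold metric of $\bar Y$.

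The orbifold charts have normal coordinates $\sqrt{t_0},\sqrt{t_1}$. Hence the volume form induced by the limit metric on $D_0=\{t_1=0\}$ is comparable, near $\Gamma$, to $|t_0|^{-1}$ times a smooth volume form. If $\mathcal V$ were constant, this unbounded form would be a multiple of a smooth form on $D_0$, which is absurd.
\end{proof}

\section{An obstruction near the central fiber}\label{sec:obs}

We keep the notation of Section \ref{sec:metric}, with $\kappa_1$ rational. Fix a norm on $N_M$ and a linear choice $a\mapsto\hat a$ of smooth representatives on $M$.

\subsection{Preliminaries on wall classes}

\begin{definition}\label{def:wall}
A class $a_*\in N_M$ is called a \emph{wall class with angle $\theta$} if
\begin{enumerate}
\item on $(Y\times T,\om_0)$, it contains a solution $\alpha_*$ with angle $\theta$,
\item on $(\Dd,\om_\Dd)$, it contains a solution $\gamma_*$ with the same angle $\theta$, and
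\item $\alpha_*|_\Dd\ne\gamma_*$.
\end{enumerate}
\end{definition}

Since $\dim\Dd=n-2$, condition (2) can hold only for subcritical $\theta$. By Lemma \ref{lem:standard} (1), condition (3) implies that
\begin{equation}\label{eq:below}
\Theta_{\om_\Dd}(\alpha_*|_\Dd)<\theta\quad\text{at some point }o\in\Dd.
\end{equation}
By Lemma \ref{lem:standard} (2), each $a\in N_M$ near $a_*$ contains a solution $\gamma_a$ on $\Dd$, depending smoothly on $a$. Denote its angle by $\theta_\Dd(a)$. It is the same on all components of $\Dd$, since they are homologous in $M$.

\begin{lemma}\label{lem:wall}
Let $\theta=(n-2)\arctan\lambda$, and suppose that $\kappa_1$ satisfies the conclusion of Proposition \ref{prop:nonconst}. Then there are wall classes with angle $\theta$ arbitrarily close to $a^0=\lambda(\kappa_1-\kappa_2)$.
\end{lemma}

\begin{proof}
The class $a^0$ contains the solutions $\lambda(\om_Y-\om_T)$ on $Y\times T$ and $\lambda\om_\Dd$ on $\Dd$, both with angle $\theta$. For $a$ near $a^0$, they deform to solutions $\alpha_a,\gamma_a$ with angles $\theta_0(a),\theta_\Dd(a)$. At $a^0$, both linearized operators are $(1+\lambda^2)^{-1}$ times the trace. So the differential of $(\theta_0,\theta_\Dd)$ sends $\kappa_1$ and $\kappa_2$ to
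\[
(1+\lambda^2)^{-1}(n-1,n-2)\quad\text{and}\quad(1+\lambda^2)^{-1}(1,0),
\]
which are linearly independent. Take $b$ as in Proposition \ref{prop:nonconst}. There is then a curve $a(\mu)\in a^0+\mu b+\RR\kappa_1+\RR\kappa_2$ with $a(0)=a^0$ along which $\theta_0=\theta_\Dd=\theta$.

The derivative of $\alpha_{a(\mu)}$ at $\mu=0$ has constant trace, so it lies in $\chi_b+\RR\om_Y+\RR\om_T$. Hence the derivative of $\Theta_{\om_\Dd}(\alpha_{a(\mu)}|_\Dd)$ at $\mu=0$ is a nonconstant function. Therefore $a(\mu)$ satisfies Definition \ref{def:wall} (3) for small $\mu\ne0$.
\end{proof}

\subsection{Statements}

\begin{theorem}\label{thm:obs}
Let $a_*$ be a wall class with angle $\theta$, and let $\nu_0>0$. There is $\eta_0>0$ with the following property. Suppose that $0<\eta<\eta_0$, and that $a\in N_M$ and $\nu\in\RR$ satisfy
\begin{equation}\label{eq:range}
|a-a_*|<\sqrt\eta,\qquad\theta_\Dd(a)<\theta-2\eta,\qquad\nu>\nu_0.
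\end{equation}
Then for all sufficiently small $s\ne0$, every smooth closed $(1,1)$-form $\alpha\in a+\nu e$ on $X_s$ satisfies
\[
\min_{X_s}\Theta_{\om_s}(\alpha)<\theta-\eta,\qquad\max_{X_s}\Theta_{\om_s}(\alpha)>\theta-1.
\]
\end{theorem}

The first inequality is the obstruction. The second serves only to exclude the angles $\theta-2\pi,\theta-4\pi,\dots$.

The theorem follows from two propositions. Set
\[
K_\eta=\{\rho\ge\eta^{16}\}\subset Y\times T.
\]
We call an upper semicontinuous function $v:K_\eta\to[-\infty,0]$ a \emph{well of level $\theta'$} if
\begin{itemize}
\item $\max v=0$, and $v\le-1$ on $\partial K_\eta$;
\item $\Theta_{\om_0}(\alpha_*+\ddb\phi)\ge\theta'$ at each interior point at which $v-\phi$ has a finite local maximum, for any smooth function $\phi$ defined near that point.
\end{itemize}
The second condition says that $v$ is a subsolution in the viscosity sense.

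\begin{proposition}\label{prop:pole}
Given $a_*$ and $\nu_0$, there is $C>0$ such that the following holds for all small $\eta>0$. Let $|a-a_*|<\sqrt\eta$, $\nu>\nu_0$ and $\theta'\ge\theta_\Dd(a)+\eta$. Suppose that there are $s_k\to0$ in $\Sigma$ and $\alpha_k\in a+\nu e$ on $X_{s_k}$ with $\Theta_{\om_{s_k}}(\alpha_k)\ge\theta'$. Then there is a well of level $\theta'-C\sqrt\eta$ on $K_\eta$.
\end{proposition}

\begin{proposition}\label{prop:cap}
Given $a_*$, for all small $\eta>0$ there is no well of level $\theta-\eta^{1/4}$ on $K_\eta$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Suppose that the first inequality fails along a sequence $s_k\to0$. Proposition \ref{prop:pole} with $\theta'=\theta-\eta$ gives a well of level $\theta-\eta-C\sqrt\eta$. For small $\eta$, this contradicts Proposition \ref{prop:cap}.

Suppose that the second inequality fails for forms $\alpha_k$ along a sequence $s_k\to0$. The involution $I$ preserves $\om_s$. By Lemma \ref{lem:beta} (1), the forms $-I^*\alpha_k$ lie in $-a+\nu e$, and their angle functions are at least $1-\theta$. Apply Proposition \ref{prop:pole} to the wall class $-a_*$, which has angle $-\theta$. Testing the resulting well with $\phi=0$ at its maximum gives $-\theta\ge1-\theta-C\sqrt\eta$. This is false for small $\eta$.
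\end{proof}

\subsection{The proof of Proposition \ref{prop:pole}}
Set
\[
\eps=\eta^8,\qquad m=\eta^{-2}.
\]
The constants $C$ below are independent of $\eta,a,\nu$ and $k$, and $k$ is taken large depending on $\eta$.

By Lemma \ref{lem:fib} (3), near $\Dd$ we can write
\[
\hat a=p^*\gamma_a+\ddb h_a,\qquad\om_s=p^*\om_\Dd+\ddb\psi_s,
\]
where $|h_a|\le C$, and $\psi_s-\varphi_s$ is a fixed smooth function on a neighborhood of $\Dd$ in $M$. The function $\psi_0$ is smooth on $Y\times T$, and its restriction to $\Dd$ is pluriharmonic. So we may assume that it vanishes on $\Dd$, and then $|\psi_0|\le C\sqrt\rho$. By Proposition \ref{prop:conv},
\begin{equation}\label{eq:psi}
m|\psi_{s_k}|\le1\qquad\text{on }\{\eps^2\le\rho\le\eps\}.
\end{equation}

Write $\alpha_k=\hat a+\nu\beta_{s_k}+\ddb u_k$. Suppose that $u_k+h_a+m\psi_{s_k}$ attains its maximum over $U_{s_k}(\eps)$ at an interior point. At that point,
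\[
\alpha_k\le\nu\beta_{s_k}+p^*\gamma_a-m(\om_{s_k}-p^*\om_\Dd).
\]
By Lemma \ref{lem:beta} (2), Proposition \ref{prop:Schwarz} and Lemma \ref{lem:linear}, it follows that
\[
\theta_\Dd(a)+\eta\le\Theta_{\om_{s_k}}(\alpha_k)\le\theta_\Dd(a)+\frac1m+Cm\sqrt\eps=\theta_\Dd(a)+(1+C)\eta^2.
\]
This is false for small $\eta$. So the maximum is attained on $\{\rho=\eps\}$, and \eqref{eq:psi} gives
\begin{equation}\label{eq:upper}
u_k\le\max_{\{\rho=\eps\}}u_k+C\qquad\text{on }\{\eps^2\le\rho\le\eps\}.
\end{equation}

Write $\alpha_*=\hat a_*+\ddb h$ on $Y\times T$. By Lemma \ref{lem:standard} (1), $\alpha_*$ is invariant under the covering involutions of both factors. So $h$ descends to a continuous function on $M$. On $X_{s_k}\cap\{\rho\ge\eps^2\}$, set
\[
v_k=u_k+\nu\log\rho-h,
\]
and normalize $u_k$ so that $\max v_k=0$. By \eqref{eq:upper}, for small $\eta$ we have
\begin{equation}\label{eq:deep}
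v_k\le C+\nu_0\log(2\eps)\le-1\qquad\text{on }\{\eps^2\le\rho\le2\eps^2\}.
\end{equation}

We now take the upper relaxed limit, as in \cite[Section 6]{CIL}. Using any distance $d$ on $\Xx$, define for $o\in X_0\cap\{\rho\ge\eps^2\}$
\[
v(o)=\lim_{j\to\infty}\sup\{v_k(o')\mid k\ge j,\ o'\in X_{s_k},\ \rho(o')\ge\eps^2,\ d(o,o')\le1/j\}.
\]
Then $v$ is upper semicontinuous and $\max v=0$. By \eqref{eq:deep}, $v\le-1$ on $\{\rho=\eps^2\}$.

Suppose that $v-\phi$ has a finite local maximum at an interior point $o$. Take product coordinates $(z,s)$ on $\Xx$ centered at $o$. Extend the smooth function $\phi-\nu\log\rho+h+|z|^4$ from $X_0$ to a function $\tilde\phi$ independent of $s$. The upper relaxed limit of $u_k-\tilde\phi$ is $v-\phi-|z|^4$, which has a strict local maximum at $o$. Hence, along a subsequence, $u_k-\tilde\phi$ has local maxima at points $o_k\to o$. At these points,
\[
\Theta_{\om_{s_k}}\left(\hat a+\nu\beta_{s_k}+\ddb\tilde\phi\right)\ge\theta'.
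\]
Letting $k\to\infty$ and using Lemma \ref{lem:beta} (3), we obtain
\[
\Theta_{\om_0}\left(\alpha_*+(\hat a-\hat a_*)+\ddb\phi\right)\ge\theta'\quad\text{at }o.
\]
Since $|\hat a-\hat a_*|_{\om_0}\le C\sqrt\eta$, Lemma \ref{lem:linear} (1) shows that the lift of $v$ to $K_\eta$ is the required well. \qed

\subsection{The proof of Proposition \ref{prop:cap}}
Suppose that $v$ is a well of level $\theta-\eta^{1/4}$. Set $\ell=16\log(1/\eta)$, so that $K_\eta=\{\rho\ge e^{-\ell}\}$. We first show that $v\le-c/\ell$ on a ball of radius comparable to $\ell^{-1/2}$. We then derive a contradiction from the linearized equation.

\emph{Step 1.} Take $o\in\Dd$ as in \eqref{eq:below}, and coordinates $(z,\zeta)\in\CC^{n-2}\times\CC^2$ centered at $o$ with $\rho=|\zeta|^2$. At $o$, the form $\ddb\rho$ is semipositive with kernel $T_o\Dd$. As $A\to\infty$, the first $n-2$ eigenvalues of $\alpha_*-A\ddb\rho$ at $o$ therefore tend to the eigenvalues of $\alpha_*|_\Dd$, and the last two tend to $-\infty$. By \eqref{eq:below}, we can fix $A>0$ such that
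\[
\frac\pi2+\sum_{j=1}^{n-1}\arctan\lambda_j\left(\alpha_*-A\ddb\rho\right)<\theta\quad\text{at }o.
\]
By continuity and Lemma \ref{lem:linear} (2), there is $0<\delta<1$, independent of $\eta$, such that
\begin{equation}\label{eq:local}
\Theta_{\om_0}\left(\alpha_*+\ddb(\delta|z|^2-A\rho)+\beta'\right)\le\theta-\delta
\end{equation}
on $\{|z|\le\delta,\ \rho\le\delta\}$, for every semipositive $\beta'$ of rank at most $1$.

Set $\rho_1=\delta^3\log2/((A+2)\ell)$. On the region $\{|z|\le\delta,\ e^{-\ell}\le\rho\le\rho_1\}$, consider
\[
\phi=\delta|z|^2+A(\rho_1-\rho)+\frac{\delta^3}{\ell}\log\frac\rho{\rho_1}.
\]
The last term lies in $[-\delta^3,0]$. So $\phi\ge0$ where $|z|=\delta$ or $\rho=\rho_1$, and $\phi\ge-1$ where $\rho=e^{-\ell}$. Thus $v\le\phi$ on the boundary of the region. The form $\ddb\log|\zeta|^2$ is semipositive of rank $1$. Hence, if $\eta^{1/4}<\delta$, \eqref{eq:local} shows that $v-\phi$ has no positive interior maximum. So $v\le\phi$ on the whole region.

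Where $|z|^2\le\rho_1$ and $\rho_1/8\le\rho\le\rho_1/2$, we have $\phi\le(A+1)\rho_1-(A+2)\rho_1$. This set contains a coordinate ball $\mathcal B$ of radius $\sqrt{\rho_1}/8$, and we conclude that
\begin{equation}\label{eq:dip}
v\le-\rho_1\qquad\text{on }\mathcal B.
\end{equation}

\emph{Step 2.} Let $\Ll$ be the linearized operator at $\alpha_*$. Choose a bump function $k$ supported in $\mathcal B$, with mean $1$ for $r_{\om_0}(\alpha_*)\om_0^n$ and with $\|k\|_{C^1}\le C\ell^{n+1}$. By \eqref{eq:lin} and the Schauder estimates, there is a smooth function $G$ on $Y\times T$ with
\[
\Ll G=k-1,\qquad\|G\|_{C^2}\le C\ell^{n+1}.
\]
Set $\phi=2\eta^{1/4}G$. Since $\ell$ is logarithmic in $\eta$, for small $\eta$ we have $|\phi|<\rho_1/2$, and outside $\mathcal B$
\[
\Theta_{\om_0}(\alpha_*+\ddb\phi)\le\theta-2\eta^{1/4}+C\eta^{1/2}\ell^{2n+2}<\theta-\eta^{1/4}.
\]
The maximum of $v-\phi$ over $K_\eta$ is larger than $-\rho_1/2$. On $\partial K_\eta$, and on $\mathcal B$ by \eqref{eq:dip}, we have $v-\phi<-\rho_1/2$. So the maximum is attained at an interior point outside $\mathcal B$. This contradicts the definition of a well, and the proof is completed. \qed

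\section{Conjugate Calabi--Yau manifolds}\label{sec:main}

In this section, we combine Theorem \ref{thm:obs} with the following existence result, which is proved in Appendix \ref{app:glue}. For $\lambda=0$ it is trivial, since the zero form is a solution.

\begin{proposition}\label{prop:glue}
Let $\lambda\in\RR$. For every sufficiently small $q>0$, there is a K\"ahler class $\kappa_1\in N_B$ with the following property. On $X_1$ with the Ricci-flat metric in $\kappa_1+\kappa_2$, the class $\lambda(\kappa_1-\kappa_2)$ contains a solution with angle $(n-2)\arctan\lambda$.
\end{proposition}

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $|\theta|<(n-2)\pi/2$. For a suitable rational $q$, the family of Section \ref{sec:family} carries line bundles $H,L$ defined over $\QQ$, with $H$ relatively ample, for which (1)--(3) of Theorem \ref{mainthm:family} hold with some $R,\delta>0$.
\end{theorem}

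\begin{proof}
Statement (1) is Lemma \ref{lem:CY}.

We first choose the K\"ahler class. Define $\lambda$ by $\theta=(n-2)\arctan\lambda$. Take a rational $q$ and a class $\kappa_1$ as in Proposition \ref{prop:glue}. Ricci-flat metrics depend smoothly on the K\"ahler class and on $s\in\Sigma$. So by Lemma \ref{lem:standard} (2), the conclusion of Proposition \ref{prop:glue} survives a small change of $\kappa_1$. We may thus assume that $\kappa_1$ is rational and satisfies the conclusion of Proposition \ref{prop:nonconst}.

Set $N=N_M\oplus\RR e$ and $a^0=\lambda(\kappa_1-\kappa_2)$. By Lemma \ref{lem:standard} (2) again, there is a ball $\mathcal U\subset N$ around $a^0$ such that, for all $s$ near $1$, each $a'\in\mathcal U$ contains a solution on $(X_s,\om_s)$. Its angle $\vartheta(a')$ is the branch of $\arg Z(a')$ with $\vartheta(a^0)=\theta$. We extend $\theta_\Dd$ by $\theta_\Dd(a+\nu e)=\theta_\Dd(a)$. By Lemma \ref{lem:beta} (4) and the proof of Lemma \ref{lem:wall}, we may shrink $\mathcal U$ so that $|\vartheta-\theta|<1$ and $d\vartheta,d\theta_\Dd$ are linearly independent on $\mathcal U$. Then $\mathcal H=\{\vartheta=\theta\}$ is a hypersurface in $\mathcal U$, on which $\theta_\Dd$ has no critical point.

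By Lemma \ref{lem:wall}, there are a wall class $a_*$ with angle $\theta$ and $\nu_0>0$ such that $a_*+2\nu_0e\in\mathcal U$. For $a=a_*$, both integrals on the right hand side of Lemma \ref{lem:beta} (4) have argument $\theta$. Hence $a_*+2\nu_0e\in\mathcal H$. Moving from this point by a distance of order $\eta$ in $\mathcal H$, we can decrease $\theta_\Dd$ by $3\eta$. So for small $\eta<\min\{\eta_0,1\}$, the conditions \eqref{eq:range} define a nonempty open subset $\mathcal H_\eta\subset\mathcal H$. We fix such an $\eta$.

Next, we show that $\mathcal H_\eta$ meets a ray spanned by a rational class. This is clear if the radial vector field is transverse to $\mathcal H_\eta$ somewhere. Otherwise, the polynomial $\mu\mapsto{\rm Im}(e^{-\ii\theta}Z(\mu a'))$ vanishes identically for all $a'\in\mathcal H_\eta$. Its coefficients of degree $0$, $1$ and $3$ give
\[
\sin\theta=0,\qquad\kappa^{n-1}a'=0,\qquad\kappa^{n-3}a'^3=0.
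\]
Then $\mathcal H_\eta$ is open in the hyperplane $\{\kappa^{n-1}a'=0\}$, and the cubic form vanishes on this hyperplane. But $a'=\kappa_1-(n-1)\kappa_2$ lies in the hyperplane, and $\kappa^{n-3}a'^3=-2\kappa^n\ne0$. This is a contradiction.

By Lemma \ref{lem:beta} (1), $N$ is spanned by line bundles on the family defined over $\QQ$. So there are such a line bundle $L$, a class $a'\in\mathcal H_\eta$ and $R'>0$ with $-2\pi c_1(L)=R'a'$. Choose $H$ and $R$ with $R\,c_1(H)=R'\kappa$. Since $\Theta_{R'\om}(R'\alpha)=\Theta_\om(\alpha)$, it suffices to consider the class $a'$ on $(X_s,\om_s)$. Statement (2) holds because $a'\in\mathcal H$.

Finally, let $s\ne0$ be small, and suppose that $\Theta_{\om_s}(\alpha)$ has oscillation less than $\eta$ for some $\alpha\in a'$. By Lemma \ref{lem:standard} (3), its range contains $\theta+2\pi k$ for some integer $k$. Theorem \ref{thm:obs} then gives
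\[
\theta-1-\eta<\theta+2\pi k<\theta,
\]
which is impossible. This proves (3).
\end{proof}

\begin{remark}
If $\theta=0$, then $a^0=0$ and $\mathcal U$ may be taken arbitrarily small. Thus, for a single polarized family, nonexistence occurs arbitrarily close to the large volume limit. On each fixed $X_s$, all sufficiently small classes do contain solutions, by Lemma \ref{lem:standard} (2). The required smallness is therefore not uniform in $s$.
\end{remark}

Consider data $(X,H,L,R)$, where $X$ is a projective $n$-fold with trivial canonical bundle, $H$ is ample, $L$ is a holomorphic line bundle and $R>0$. We call the data \emph{$\theta$-solvable} if $L$ has a dHYM connection with angle $\theta$ for the Ricci-flat metric in $R\,c_1(H)$.

\begin{corollary}\label{cor:conj}
Let $n\ge3$ and $|\theta|<n\pi/2$.
\begin{enumerate}
\item If $|\theta|\ge(n-2)\pi/2$ and $(X,H,L,R)$ is $\theta$-solvable, then so is $(X^\tau,H^\tau,L^\tau,R)$ for every automorphism $\tau$ of $\CC$.
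\item If $|\theta|<(n-2)\pi/2$, there are $\theta$-solvable data with holonomy ${\rm SU}(n)$, with $(X,H,L)$ defined over $\QQ(\sqrt2)$, such that $(X^\tau,H^\tau,L^\tau,R)$ is not solvable for any angle when $\tau(\sqrt2)=-\sqrt2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (2), the two real embeddings map $\QQ(\sqrt2)$ onto a dense subset of $\RR^2$. So there is $s\in\QQ(\sqrt2)$ with $|s-1|<\delta$ and $0<|\tau(s)|<\delta$. The family of Theorem \ref{thm:main} is defined over $\QQ$, so the conjugate of its fiber over $s$ is its fiber over $\tau(s)$.

For (1), replacing $L$ by $L^{-1}$ if necessary, we may assume that $\theta>0$. Set $\kappa=R\,c_1(H)$, $a=-2\pi c_1(L)$ and $\theta'=n\pi/2-\theta\in(0,\pi]$. A necessary condition for solvability is $(a+\ii\kappa)^n\in\RR_{>0}e^{\ii\theta'}$, and we assume it. If $\theta'<\pi$, then by \cite[Corollary 1.5]{CLT} solvability is equivalent to
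\[
\int_V{\rm Re}(a+\ii\kappa)^d-\cot\theta'\,{\rm Im}(a+\ii\kappa)^d>0
\]
for all subvarieties $V$ of dimension $0<d<n$. If $\theta'=\pi$, then by the recent preprint \cite[Theorem 1.3]{FLZZ} it is equivalent to
\[
\int_V\kappa^{d-j}\,{\rm Im}(a+\ii\kappa)^j>0,\qquad1\le j\le\min\{d,n-1\},
\]
for all subvarieties $V$ of dimension $d\le n$. Conjugation gives a bijection between subvarieties which preserves the intersection numbers of $H$ and $L$. So it preserves all these conditions.
\end{proof}

\begin{remark}
Allowing reducible holonomy, we see the phenomenon on a single Ricci-flat manifold. With $X$ as in (2), conjugation by $\tau$ preserves the polarized manifold $X\times X^\tau$ and exchanges the pullbacks of $L$ and $L^\tau$. The first pullback has a dHYM connection, and the volume functional shows that the second has none.

Indeed, $r_\om(\alpha)^2$ is the sum of the squared Riemannian norms of the forms $\alpha^k/k!$ (compare \cite[Lemma A.2]{KY}). So it does not increase under restriction to a slice $\{o\}\times X^\tau$. On each slice, $\int r_\om(\alpha)\om^n\ge|Z|$ by \eqref{eq:polar}. For a solution on the product, Fubini's theorem forces equality on every slice. The restrictions would then be solutions on $X^\tau$.
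\end{remark}

\section{Deformed Donaldson--Thomas connections}\label{sec:dDT}

We recall the definitions used in \cite{KY}. A Hermitian connection $\nabla$ on a line bundle over a $G_2$-manifold with $3$-form $\varphi$ is a \emph{$G_2$-dDT connection} if
\[
\frac16F_\nabla^3+F_\nabla\wedge*\varphi=0.
\]
Over a $\Sp$-manifold, it is a \emph{$\Sp$-dDT connection} if
\[
\pi^2_7\left(F_\nabla+\frac16*F_\nabla^3\right)=0,\qquad\pi^4_7(F_\nabla^2)=0,
\]
where $\pi^k_7$ is the projection onto the irreducible component of rank $7$. Moduli spaces are taken modulo unitary gauge transformations.

Let $(X,\om,\Om)$ be a Calabi--Yau $n$-fold with Ricci-flat $\om$ and normalized holomorphic volume form $\Om$. If $n=3$, then $S^1\times X$ has the torsion-free $G_2$-structure $dx\wedge\om+{\rm Re}\,\Om$, where $x$ is the coordinate of $S^1$. If $n=4$, then $X$ has the torsion-free $\Sp$-structure $\om^2/2+{\rm Re}\,\Om$.

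\begin{theorem}\label{thm:dDT}
Take the family of Theorem \ref{thm:main} with $\theta=0$.
\begin{enumerate}
\item If $n=3$, the moduli space of $G_2$-dDT connections of the pullback of $L_s$ to $S^1\times X_s$ is a circle for $|s-1|<\delta$, and is empty for $0<|s|<\delta$.
\item If $n=4$, the moduli space of $\Sp$-dDT connections of $L_s$ is a point for $|s-1|<\delta$, and is empty for $0<|s|<\delta$.
\end{enumerate}
In each case, the two alternatives occur on a pair of conjugate fibers defined over $\QQ(\sqrt2)$.
\end{theorem}

\begin{proof}
Let $\mathcal M_s$ be the moduli space of dHYM connections of $L_s$ with phase $1$. By Lemma \ref{lem:standard} (1), the curvature of such a connection is unique, and $X_s$ is simply connected. So by Theorem \ref{thm:main}, $\mathcal M_s$ is a point for $|s-1|<\delta$ and is empty for $0<|s|<\delta$.

For $n=3$, the $G_2$-dDT moduli space of the pullback is homeomorphic to $S^1\times\mathcal M_s$ by \cite[Theorem 7.3]{KY}. For $n=4$, the $\Sp$-dDT connections of a holomorphic line bundle are exactly its dHYM connections with phase $1$, by \cite[Theorem 7.5]{KY}. The last assertion follows as in Corollary \ref{cor:conj} (2).
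\end{proof}

\appendix

\section{The proof of Proposition \ref{prop:glue}}\label{app:glue}

For small $q$, the manifold $X_1$ consists of two pieces joined by a long neck. Each piece is close to the product of a compact Ricci-flat manifold and an asymptotically cylindrical one, and on such a product we can write down a solution. We glue these solutions by the usual long neck method (compare \cite{Ko}).

\subsection{The two pieces}
Set
\[
V_1=B,\quad\sigma_1=\sigma,\quad E_1=D,\qquad V_2=S_1,\quad\sigma_2=1/(t+1),\quad E_2=T.
\]
Then $X_1=\{\sigma_1\sigma_2=1/q\}\subset V_1\times V_2$. By Lemma \ref{lem:fib}, $V_i$ is a product with fiber $E_i$ over the disc $\{1<|\sigma_i|\le\infty\}$. Set $V_i^\circ=\{\sigma_i\ne\infty\}$ and $d_i=\dim V_i$. There is a holomorphic volume form $\Om_i$ on $V_i^\circ$ which, over this disc, has the form
\[
\Om_i=h_i(1/\sigma_i)\,\Om_{E_i}\wedge d\log\sigma_i,
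\]
where $h_i$ is holomorphic and $h_i(0)=1$. Set $\om_c=\ii\,d\log\sigma_i\wedge d\log\bar\sigma_i$. On $X_1$, this does not depend on $i$.

We use two results of \cite[Theorem 4.1 and Proposition 2.7]{HHN}. Let $(V,\om)$ be an asymptotically cylindrical K\"ahler $d$-fold with one end, and let $k$ be a function which decays exponentially with all derivatives.
\begin{itemize}
\item If $\int(e^k-1)\om^d=0$, there is a K\"ahler form $\om+\ddb\phi$ with $(\om+\ddb\phi)^d=e^k\om^d$.
\item If $\int k\,\om^d=0$, there is a function $\phi$ with $\Delta_\om\phi=k$.
\end{itemize}
In both cases, $\phi$ decays exponentially with all derivatives.

Fix a K\"ahler class $k_1\in N_B$ and set $k_2=\kappa_2+\ff$. Let $\om_{E_i}$ be the Ricci-flat metric in $k_i|_{E_i}$. By Lemma \ref{lem:fib} (3), a K\"ahler form in $k_i$ differs from $\om_{E_i}$ by $\ddb$ of a function over $\{|\sigma_i|>1\}$. Cutting off this function by a function of $|\sigma_i|$, we obtain a closed form $\om_i'\in k_i$ on $V_i$. It is K\"ahler for $|\sigma_i|\le2$, positive on the fibers for $|\sigma_i|\ge2$, and equal to $\om_{E_i}$ for $|\sigma_i|\ge3$.

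Let $b_i$ be a positive area form on the $\sigma_i$-plane which is large on $\{2\le|\sigma_i|\le3\}$ and equals $\om_c$ near infinity. Then $\om_i'+b_i$ is a K\"ahler metric on $V_i^\circ$ with a cylindrical end. Let $dV_i$ be the constant multiple of $\Om_i\wedge\overline{\Om_i}$ which is asymptotic to $(\om_i'+b_i)^{d_i}$. Making $b_i$ larger or smaller than $\om_c$ on a long annulus in $\{|\sigma_i|>3\}$, we arrange that $\int((\om_i'+b_i)^{d_i}-dV_i)=0$. We then obtain Ricci-flat metrics
\[
\om_{(i)}=\om_i'+b_i+\ddb\phi_i,\qquad\om_{(i)}^{d_i}=dV_i,
\]
with exponentially decaying $\phi_i$.

Let $b_3$ be a $2$-form on the $\sigma_2$-plane which equals $\om_c$ near infinity. The form $2b_3-\om_{(2)}$ is asymptotic to $\om_c-\om_{E_2}$, so its trace decays exponentially. Changing $b_3$ on a compact set, we make the integral of this trace zero. Then there is an exponentially decaying $\phi_3$ such that
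\[
\chi=2b_3-\om_{(2)}+\ddb\phi_3
\]
is traceless. Since $V_2$ is a surface, the two eigenvalues of $\chi$ are opposite. Hence, with $\theta=(n-2)\arctan\lambda$, both pairs
\begin{equation}\label{eq:models}
\begin{aligned}
(\om,\chi')&=(\om_{(1)}+\om_{E_2},\ \om_{(1)}-\om_{E_2})&&\text{on }V_1^\circ\times E_2,\\
(\om,\chi')&=(\om_{E_1}+\om_{(2)},\ \om_{E_1}+\chi)&&\text{on }E_1\times V_2^\circ
\end{aligned}
\end{equation}
satisfy $\Theta_\om(\lambda\chi')=\theta$ and $\tr_\om\chi'=n-2$. Both are asymptotic to the pair $\om_{E_1}+\om_c\pm\om_{E_2}$.

\subsection{The approximate solution}
Set $\ell=\log(1/q)$ and $\xi=\log|\sigma_1|-\ell/2=\ell/2-\log|\sigma_2|$. We call a quantity \emph{negligible} if it is $O(e^{-c\ell})$ in every $C^k$-norm, for some $c>0$.

Let $c_1$ be a fixed cut-off function of $\xi$ which is $1$ for $\xi\le-1$ and $0$ for $\xi\ge0$, and set $c_2(\xi)=c_1(-\xi)$. Define $2$-forms $b,b'$ on $\PP^1$ by $b=b'=b_1$ for $\xi\le0$, and by $b=b_2$, $b'=2b_3-b_2$ for $\xi\ge0$. They are smooth for large $\ell$. On $X_1$, set
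\begin{align*}
\tilde\om&=\om_1'+\om_2'+b+\ddb(c_1\phi_1+c_2\phi_2),\\
\tilde\chi&=\om_1'-\om_2'+b'+\ddb\left(c_1\phi_1+c_2(\phi_3-\phi_2)\right).
\end{align*}
The pair $(\tilde\om,\tilde\chi)$ agrees with the models \eqref{eq:models} for $\xi\le-1$ and $\xi\ge1$, and differs negligibly from them in between. So $\tilde\om$ is K\"ahler with uniformly bounded geometry, and its diameter and volume are at most $C\ell$. The functions $\Theta_{\tilde\om}(\lambda\tilde\chi)-\theta$ and $\tr_{\tilde\om}\tilde\chi-(n-2)$ are negligible.

Up to sign, the holomorphic volume form $\Om$ of $X_1$ is $h_2(1/\sigma_2)\Om_1\wedge\Om_{E_2}$ for $\xi\le0$ and $h_1(1/\sigma_1)\Om_{E_1}\wedge\Om_2$ for $\xi\ge0$. Let $dV$ be the multiple of $\Om\wedge\bar\Om$ with the same mass as $\tilde\om^n$. Then $dV/\tilde\om^n-1$ is negligible.

We compute the classes. We have $[\tilde\om]=\kappa_1+\kappa_2=:\kappa$, where $\kappa_1=k_1+(1+\int b)\ff$ is a K\"ahler class in $N_B$. Also $[\tilde\chi]=\kappa_1-\kappa_2+\mu\ff$ for some $\mu\in\RR$. Now $n(\kappa_1-\kappa_2)\kappa^{n-1}=(n-2)\kappa^n$, and $\ff\kappa^{n-1}$ is a positive number independent of $q$. Integrating the trace of $\tilde\chi$, we see that $\mu$ is negligible. After subtracting from $b'$ a negligible multiple of a fixed bump form in $\{|\xi|\le1\}$, we may assume that $[\tilde\chi]=\kappa_1-\kappa_2$.

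\subsection{The perturbation}
The Ricci curvature of $\tilde\om$ is negligible. By \cite{LY}, the first nonzero eigenvalue of its Laplacian is therefore at least $c\ell^{-2}$.

Let $\om$ be a K\"ahler form uniformly comparable to $\tilde\om$, and let $\Psi$ be a closed positive $(n-1,n-1)$-form uniformly comparable to $\tilde\om^{n-1}$. Suppose that both are uniformly bounded in $C^{0,1/2}$. Set $\mathcal Pu=\ddb u\wedge\Psi/\om^n$. For $u$ of mean zero, integration by parts gives $\|u\|_{L^2}\le C\ell^2\|\mathcal Pu\|_{L^2}$. The local Schauder estimates then give
\begin{equation}\label{eq:inverse}
\|u\|_{C^{2,1/2}}\le C\ell^3\|\mathcal Pu\|_{C^{0,1/2}}.
\end{equation}
Thus $\mathcal P$ is invertible on functions of mean zero, with a bound polynomial in $\ell$.

Now let $\mathcal F(u)$ be a polynomial in $\ddb u$ with coefficients uniformly bounded in $C^{0,1/2}$. Suppose that its values have mean zero, that its linearization at $0$ is such an operator $\mathcal P$, and that $\mathcal F(0)$ is exponentially small in $C^{0,1/2}$. By \eqref{eq:inverse} and the contraction principle, $\mathcal F$ has a zero which is exponentially small in $C^{2,1/2}$ for large $\ell$. It is smooth by elliptic regularity.

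We apply this first to
\[
\mathcal F(u)=\left((\tilde\om+\ddb u)^n-dV\right)/\tilde\om^n.
\]
It follows that the Ricci-flat metric $\om\in\kappa$ is exponentially close to $\tilde\om$ in $C^{0,1/2}$. We then apply it to
\[
\mathcal F(u)={\rm Im}\left(e^{-\ii\theta}\left(\om+\ii(\lambda\tilde\chi+\ddb u)\right)^n\right)/\om^n.
\]
The values have mean zero, because
\[
Z(\lambda(\kappa_1-\kappa_2))=(1+\ii\lambda)^{n-1}(1-\ii\lambda)\kappa^n
\]
has argument $\theta$. The linearization has $\Psi=n\,{\rm Re}(e^{-\ii\theta}(\om+\ii\lambda\tilde\chi)^{n-1})$. This is uniformly positive by \eqref{eq:lin} applied to the models \eqref{eq:models}. We obtain a form in $\lambda(\kappa_1-\kappa_2)$ whose angle function is close to $\theta$ and congruent to $\theta$ modulo $\pi$. It is a solution with angle $\theta$, and the proof is completed. \qed

\section{Notation}\label{app:notation}

\begin{center}
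\begin{tabular}{|l|l|}
\hline
Notation & Meaning\\ \hline\hline
$\Theta_\om(\alpha)$, $r_\om(\alpha)$ & The lifted argument and the modulus of $(\om+\ii\alpha)^n/\om^n$\\
$Z(a)$ & $\int([\om]+\ii a)^n$\\
$B$, $S_s$ & The fibrations over $\PP^1$ with fibers $D$ and $T$\\
$X_s$ & $B\times_{\PP^1}S_s$, a double cover of $M=B\times\PP^1$\\
$Y$ & The double cover of $B$ with $X_0=(Y\times T)/\iota$\\
$\Dd$, $p$ & The singular set of $X_0$ and the local projection onto it\\
$\rho$ & A function comparable to the squared distance to $\Dd$ in $Y\times T$\\
$U_s(\eps)$ & $X_s\cap\{\rho\le\eps\}$\\
$N_B$, $N_M$ & The spaces of $(1,1)$-classes used on $B$ and $M$\\
$\kappa=\kappa_1+\kappa_2$ & The class of the Ricci-flat metric $\om_s$\\
$\beta_s$, $e$ & The form of Lemma \ref{lem:beta} and its class\\
$\theta_\Dd(a)$ & The angle of the solution in the class $a$ on $\Dd$\\
\hline
\end{tabular}
\end{center}

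\begin{thebibliography}{99}

\bibitem{BLMNPS} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, Stability conditions in families, Publ. Math. IH\'ES 133 (2021), 157--325.

\bibitem{Be} A. Beauville, Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle, J. Differential Geom. 18 (1983), 755--782.

\bibitem{COS} B. Charbonneau, G. Oliveira and R. Sena-Dias, Deformed Hermitian--Yang--Mills equation on the manifold of full flags, arXiv:2607.08622.

\bibitem{Chen} G. Chen, The J-equation and the supercritical deformed Hermitian--Yang--Mills equation, Invent. Math. 225 (2021), 529--602.

\bibitem{CLT} J. Chu, M.-C. Lee and R. Takahashi, A Nakai--Moishezon type criterion for supercritical deformed Hermitian--Yang--Mills equation, J. Differential Geom. 126 (2024), 583--632.

\bibitem{CJY} T. C. Collins, A. Jacob and S.-T. Yau, $(1,1)$ forms with specified Lagrangian phase: a priori estimates and algebraic obstructions, Camb. J. Math. 8 (2020), 407--452.

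\bibitem{CS} T. C. Collins and Y. Shi, Stability and the deformed Hermitian--Yang--Mills equation, arXiv:2004.04831.

\bibitem{CY} T. C. Collins and S.-T. Yau, Moment maps, nonlinear PDE, and stability in mirror symmetry, arXiv:1811.04824.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{DGG} E. Di Nezza, V. Guedj and H. Guenancia, Families of singular K\"ahler--Einstein metrics, arXiv:2003.08178.

\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, Singular K\"ahler--Einstein metrics, J. Amer. Math. Soc. 22 (2009), 607--639.

\bibitem{Fan} Y.-W. Fan, Notes on the deformed Hermitian--Yang--Mills equations and the large scaling limits of stability conditions, arXiv:2604.22246.

\bibitem{FLZZ} J. Fu, X. Li, D. Zhang and Z. Zhang, Nakai--Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds, arXiv:2609.40238.

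\bibitem{FYZ} J. Fu, S.-T. Yau and D. Zhang, The critical LYZ equation in K\"ahler geometry, arXiv:2511.21492.

\bibitem{HHN} M. Haskins, H.-J. Hein and J. Nordstr\"om, Asymptotically cylindrical Calabi--Yau manifolds, J. Differential Geom. 101 (2015), 213--265.

\bibitem{JS} A. Jacob and N. Sheu, The deformed Hermitian--Yang--Mills equation on the blowup of $\PP^n$, arXiv:2009.00651.

\bibitem{JY} A. Jacob and S.-T. Yau, A special Lagrangian type equation for holomorphic line bundles, Math. Ann. 369 (2017), 869--898.

\bibitem{KY} K. Kawai and H. Yamamoto, Mirror of volume functionals on manifolds with special holonomy, Adv. Math. 405 (2022), 108515.

\bibitem{Ko} A. Kovalev, Twisted connected sums and special Riemannian holonomy, J. Reine Angew. Math. 565 (2003), 125--160.

\bibitem{LYZ} N. C. Leung, S.-T. Yau and E. Zaslow, From special Lagrangian to Hermitian--Yang--Mills via Fourier--Mukai transform, Adv. Theor. Math. Phys. 4 (2000), 1319--1341.

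\bibitem{LLL} C. Li, Z. Liu, Z. Liu, E. Macr\`i, A. Perry, P. Stellari and X. Zhao, Stability conditions and moduli spaces on projective families, arXiv:2607.28411.

\bibitem{LY} P. Li and S.-T. Yau, Estimates of eigenvalues of a compact Riemannian manifold, Proc. Sympos. Pure Math. 36 (1980), 205--239.

\bibitem{Lu} Y.-C. Lu, Holomorphic mappings of complex manifolds, J. Differential Geom. 2 (1968), 299--312.

\bibitem{MMMS} M. Mari\~no, R. Minasian, G. Moore and A. Strominger, Nonlinear instantons from supersymmetric $p$-branes, J. High Energy Phys. 2000, no. 1, Paper 5.

\bibitem{MS} C. Mooney and O. Savin, Non $C^1$ solutions to the special Lagrangian equation, arXiv:2303.14282.

\bibitem{NV} N. Nadirashvili and S. Vl\u{a}du\c{t}, Singular solution to special Lagrangian equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 1179--1188.

\bibitem{RZ} X. Rong and Y. Zhang, Continuity of extremal transitions and flops for Calabi--Yau manifolds, J. Differential Geom. 89 (2011), 233--269.

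\bibitem{RuZ} W.-D. Ruan and Y. Zhang, Convergence of Calabi--Yau manifolds, Adv. Math. 228 (2011), 1543--1589.

\bibitem{Sch} C. Schoen, On fiber products of rational elliptic surfaces with section, Math. Z. 197 (1988), 177--199.

\bibitem{Se} J.-P. Serre, Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes, C. R. Acad. Sci. Paris 258 (1964), 4194--4196.

\bibitem{To} V. Tosatti, Limits of Calabi--Yau metrics when the K\"ahler class degenerates, J. Eur. Math. Soc. 11 (2009), 755--776.

\bibitem{WY} D. Wang and Y. Yuan, Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems, Amer. J. Math. 135 (2013), 1157--1177.

\bibitem{Zh} J. Zhang, A note on the supercritical deformed Hermitian--Yang--Mills equation, arXiv:2302.06592.

\end{thebibliography}

\end{document}
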